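\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{teo}[prop]{Theorem}
\newtheorem{lema}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\TO}{\mathrm{Top}/\mathrm{O}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sym}{\mathrm{Sym}}

\title[Isospectral smooth structures]{Strongly isospectral manifolds that are homeomorphic but not diffeomorphic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{58J53 (primary); 57R55, 57K41, 14J29 (secondary).}
\keywords{isospectral, exotic smooth structures, almost-conjugate subgroups, K\"ahler--Einstein surfaces, exotic tori}

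\begin{document}

\begin{abstract}
We show that the Laplace spectrum and the homeomorphism type of a closed Riemannian manifold do not determine its smooth structure. In every dimension $n\ge4$ we construct arbitrarily large families of strongly isospectral manifolds that are pairwise homeomorphic and pairwise nondiffeomorphic. For $n=4$ they are complex surfaces with their K\"ahler--Einstein metrics. We also prove that, for $n\ge8$, the standard $n$-torus and an exotic $n$-torus carry strongly isospectral metrics, and we give simply connected examples that are isospectral on functions.
\end{abstract}

\maketitle

\section*{Introduction}

Two closed Riemannian manifolds are \emph{isospectral} if their Laplace operators on functions have the same eigenvalues with the same multiplicities. They are \emph{strongly isospectral} if this holds for every natural self-adjoint elliptic operator, and so in particular for the Hodge Laplacian on forms of each degree.

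Milnor's isospectral flat tori \cite{Mi1} are diffeomorphic and not isometric. Vign\'eras \cite{Vi} and Ikeda \cite{Ik} found isospectral manifolds that are not homeomorphic, and An, Yu and Yu \cite{AYY} found simply connected ones. Lauret, Miatello and Rossetti \cite{LMR} showed that even strongly isospectral manifolds can have different rational cohomology rings. These results leave aside the level between geometry and topology: \emph{if two isospectral manifolds are homeomorphic, must they be diffeomorphic?} In other words, can one hear an exotic smooth structure?

In dimensions at most three, homeomorphic manifolds are diffeomorphic. In higher dimensions some exotic structures are detected by eta invariants (see \cite{KrS}, \cite{St}). The closest work we know in the negative direction is that of Cavenaghi, do \'O and Speran\c ca \cite{CDS}. They obtain homeomorphic, nondiffeomorphic manifolds with isometric actions of a compact Lie group and the same \emph{basic} spectrum, which is the part of the spectrum carried by the invariant functions. As far as we know, the question has remained open for the whole spectrum.

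The purpose of this paper is to answer it in the negative in all the remaining dimensions. For every $n\ge4$ we construct arbitrarily large families of strongly isospectral $n$-manifolds that are pairwise homeomorphic and pairwise nondiffeomorphic (Theorem~\ref{thm:main}). In dimension four the metrics are K\"ahler--Einstein.

The idea comes from \cite{LMR}. Almost-conjugate elementary abelian groups agree in every count made one element at a time, and this is all that the spectrum records. Their multiplicative invariants may nevertheless differ. In \cite{LMR} these invariants are wedge products of invariant forms, and they show up in the cohomology ring. Here the invariant is the rank of an alternating form restricted to the subgroup, that is, the number of its nonzero wedge powers. We arrange that the homeomorphism type forgets this rank and the smooth structure retains it.

The subgroups are constructed in Section~\ref{s:construction}, and Section~\ref{s:main} turns them into manifolds. In dimension four the rank controls the divisibility of the canonical class on finite covers. In higher dimensions it is read off from the Kirby--Siebenmann class of a smoothing.

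The last section treats two special situations. Theorem~\ref{thm:tori} shows that for $n\ge8$ the standard torus and an exotic torus have strongly isospectral metrics. Theorem~\ref{thm:sc} gives simply connected families, starting in dimension $86$, that are isospectral on functions. Our methods do not reach exotic spheres; this and other questions are stated in Remark~\ref{rem:open}.

\section{Preliminaries}\label{s:prelim}

Manifolds are closed and connected unless we say otherwise. This section collects the known results that we shall use.

\subsection*{Sunada's method}

Two subgroups of a finite group $G$ are \emph{almost-conjugate} if they meet each conjugacy class of $G$ in the same number of elements.

\begin{teo}[\cite{Su}, \cite{DG}]\label{thm:sunada}
Let a finite group $G$ act freely and isometrically on a Riemannian manifold $X$, and let $C,C'$ be almost-conjugate subgroups. Then $X/C$ and $X/C'$ are strongly isospectral.
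\end{teo}

We may choose any smooth structure and any metric on $X/G$ and lift both to $X$, $X/C$ and $X/C'$. The theorem applies to every such choice.

\subsection*{Four-manifolds}

In (F1)--(F3) the manifolds are oriented, have dimension four and have finite fundamental group $\pi$.

\begin{enumerate}
\item[(F1)] (\cite{Kr}; see \cite[Lemma 4.1]{HKT}.) Suppose that $M,M'$ are smooth, that their universal covers are not spin, and that they have the same signature, the same Euler characteristic and the same image of the fundamental class in $H_4(\pi;\Z)$. Then $M\#j(S^2\times S^2)$ and $M'\#j(S^2\times S^2)$ are homeomorphic for some $j$.

\item[(F2)] (\cite[Theorem B]{HK2}.) If $M\#j(S^2\times S^2)$ and $M'\#j(S^2\times S^2)$ are homeomorphic and $M$ has $S^2\times S^2$ as a topological connected summand, then $M$ and $M'$ are homeomorphic.

\item[(F3)] (\cite{FQ}; see \cite[\S2.1]{PRT}.) Let $\lambda$ be the $\Z[\pi]$-valued intersection form on $\pi_2(M)$. If there are $a,b$ with $\lambda(a,a)=\lambda(b,b)=0$ and $\lambda(a,b)=1$, then $M$ has $S^2\times S^2$ as a topological connected summand.

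\item[(F4)] (\cite{Wi}, \cite{FM}; see \cite[\S7.4]{Mo}.) On a minimal complex surface of general type with $p_g>0$, the only spin$^c$ structures with nonzero Seiberg--Witten invariant are the canonical one and its conjugate. Hence an orientation preserving diffeomorphism $f:M\to M'$ of two such surfaces satisfies $f^*c_1(K_{M'})=\pm c_1(K_M)$ in $H^2(M;\Z)$.
\end{enumerate}

\subsection*{Smooth structures in higher dimensions}

Let $M$ be a smooth manifold of dimension at least five.

\begin{enumerate}
\item[(S1)] (\cite[Essays I and IV]{KS}.) Concordance classes of smooth structures on the topological manifold $M$ correspond to elements $\sigma$ of the abelian group $[M,\TO]$, with the given structure corresponding to $0$. The correspondence commutes with pullback by finite smooth coverings, in particular by diffeomorphisms. Concordant structures are diffeomorphic, and we write $M_\sigma$ for the resulting smooth manifold. The class $TM_\sigma-TM\in\widetilde{KO}(M)$ is, up to sign, the image of $\sigma$ under $\TO\to B\mathrm O$.

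\item[(S2)] (\cite[Essay V]{KS}.) One has $\pi_3(\TO)=\Z_2$, and $\pi_i(\TO)=0$ for the other $i\le6$. Thus for finite complexes $K$ there is a natural homomorphism
\[
\kappa:[K,\TO]\longrightarrow H^3(K;\F_2),
\]
and it is bijective when $\dim K\le6$.

\item[(S3)] (\cite{FJ}.) If $M$ has a metric of nonpositive curvature, then a self-homotopy equivalence of $M\times[0,1]$ that restricts to a homeomorphism of the boundary is homotopic, relative to the boundary, to a homeomorphism.

\item[(S4)] (\cite[\S9]{Mi2}.) Let $K=S^7\cup_7e^8$. The group $\widetilde{KO}(K)\cong\Z_7$ is generated by the pullback of a generator of $\widetilde{KO}(S^8)$. Its elements are stably trivial as topological microbundles, so they all come from $[K,\TO]$.
\end{enumerate}

Suppose now that $M$ is a torus $T^n$, or a product $\Sigma'\times\Sigma\times T^l$ in which $\Sigma',\Sigma$ are orientable surfaces of different genera, both at least two. We call a diffeomorphism of $M$ \emph{standard} if it is linear, in the first case, or if it has the form
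\begin{equation}\label{eq:standard}
f(x,y,z)=\big(f_1(x),\,f_2(y),\,Az+w(x,y)\big)
\end{equation}
in the second. Here $f_1,f_2$ are diffeomorphisms, $A\in\mathrm{GL}_l(\Z)$, and $w:\Sigma'\times\Sigma\to T^l$ is smooth. For tori, the next lemma belongs to the classification of fake tori \cite{HS}, \cite{Wa}.

\begin{lema}\label{lem:standard}
Let $M$ be as above, with $\dim M\ge5$. If $M_\sigma$ and $M_{\sigma'}$ are diffeomorphic, then $\kappa(\sigma)=f^*\kappa(\sigma')$ for some standard diffeomorphism $f$.
\end{lema}

\begin{proof}
We first check that every automorphism of $\pi_1(M)$ is induced, up to conjugation, by a standard diffeomorphism. This is clear for a torus. In the second case an automorphism preserves the center $\Z^l$, so it has the form $(\gamma,v)\mapsto(\phi(\gamma),Av+\psi(\gamma))$, where $\phi$ is an automorphism of $\pi_1(\Sigma')\times\pi_1(\Sigma)$ and $\psi$ is a homomorphism to $\Z^l$. The elements of this product with nonabelian centralizer are exactly those lying in one of the two factors. The factors are not isomorphic, so $\phi$ preserves each of them. The Dehn--Nielsen theorem now gives $f_1$ and $f_2$, and $\psi$ is induced by a smooth map $w$.

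A diffeomorphism $h:M_\sigma\to M_{\sigma'}$ is a homeomorphism of the aspherical manifold $M$, so it is homotopic to a standard diffeomorphism $f$. By (S3) there is a homeomorphism of $M\times[0,1]$ equal to $h$ at one end and to $f$ at the other. Pulling back the smooth structure of $M_{\sigma'}\times[0,1]$ by it gives a concordance between $\sigma$ and $f^*\sigma'$. Now apply $\kappa$.
\end{proof}

\section{Construction of almost-conjugate subgroups}\label{s:construction}

We fix an integer $N\ge1$ for the rest of the paper.

\begin{defi}\label{def:family}
Let $F$ be a finite group, $V$ a finite $\F_p[F]$-module and $\omega$ an $F$-invariant alternating form on $V$. Subspaces $C_0,\dots,C_N$ of $V$ form a \emph{rank family} if
\begin{enumerate}
\item[(a)] each $F$-orbit in $V$ meets all the $C_r$ in the same number of elements;
\item[(b)] the restriction of $\omega$ to $C_r$ has rank $2r$.
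\end{enumerate}
\end{defi}

By (a), the $C_r$ have the same dimension. Let $1\to V\to G\to F\to1$ be any extension inducing the given action on $V$. The conjugacy classes of $G$ contained in $V$ are the $F$-orbits, so the $C_r$ are pairwise almost-conjugate in $G$.

\begin{prop}\label{prop:families}
There is a rank family $C_0,\dots,C_N$ in each of the following cases.
\begin{enumerate}
\item[(A)] $V=\F_3^{4N}$, $\omega$ is nondegenerate and $F=\Sp(V)$. Here $\dim C_r=2N$.

\item[(B)] $V=V_1^N$ and $F=F_1^N$, where $V_1$ is the $\F_2$-space of subsets of even cardinality of $\{1,\dots,6\}$ and $F_1=\langle(12)(34),(12)(56)\rangle\cong\Z_2^2$. The form is the orthogonal sum of $N$ copies of $\omega_1(I,J)=|I\cap\tau J|$, where $\tau=(12)(34)(56)$.

\item[(C)] $V=V_1^N$ and $F=F_1^N$, where $V_1$ is the $\F_2$-space of subsets of even cardinality of $\F_7$ and $F_1=\{x\mapsto ax+b: a\in\{1,2,4\},\ b\in\F_7\}$. The form is the orthogonal sum of $N$ copies of $\omega_1(I,J)=|I\cap J|$. Here $|F|=21^N$ is odd and $C_r\ne V$.
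\end{enumerate}
\end{prop}

\begin{proof}
In case (A), take a symplectic basis $a_1,\dots,a_{2N},b_1,\dots,b_{2N}$ and set
\[
C_r=\langle a_1,\dots,a_{2N-r},\,b_1,\dots,b_r\rangle .
\]
Condition (b) holds because $r\le2N-r$. Condition (a) holds because $\Sp(V)$ is transitive on the nonzero vectors.

In cases (B) and (C), addition is symmetric difference. It suffices to find $C,C'\subset V_1$ on which $\omega_1$ has ranks $0$ and $2$, together with a bijection $C\to C'$ preserving $F_1$-orbits. We can then take
\begin{equation}\label{eq:Cr}
C_r=(C')^{r}\oplus C^{N-r}.
\end{equation}
Put $U=\{1,\dots,6\}$ and write $ij$ for $\{i,j\}$. Each of our subspaces has eight elements: $\emptyset$, $U$, the three pairs listed below, and the complements of these pairs in $U$.
\[
\begin{array}{c|cc}
 & C & C'\\ \hline
\text{(B)} & 13,\ 15,\ 35\quad & 13,\ 25,\ 46\\
\text{(C)} & 16,\ 25,\ 34\quad & 12,\ 24,\ 14
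\end{array}
\]
In all four subspaces $U$ is orthogonal to every element. The form vanishes on the pairs in $C$, while $\omega_1(13,25)=1$ in (B) and $\omega_1(12,24)=1$ in (C). So the ranks are $0$ and $2$.

In (B), the element $(12)(34)$ sends $15$ to $25$, and $(34)(56)$ sends $35$ to $46$. Since $F_1$ fixes $U$, the complements are matched as well.

In (C), the map $x\mapsto2x$ fixes $U$ and permutes each list of three pairs cyclically. The map $x\mapsto4x+5$ sends $16$ to $12$, and $x\mapsto x+1$ sends $U\smallsetminus16$ to $U\smallsetminus12$. Thus the six pairs lie in one orbit, and so do their six complements.
\end{proof}

\begin{rem}
Viewed as diagonal representations of $\Z_2^3$, the two subspaces in (B) are the pair obtained by the flip in the proof of the main theorem of \cite{LMR}, with parameters $k=3$ and $q=0$. They are also a classical pair of binary codes with the same weight enumerator. Case (C) places the same pair inside a module for a group of odd order. The subgroups in (A) are related to the examples of Blasius \cite{Bl} and Larsen \cite{La} of projective representations that are conjugate element by element but not globally.
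\end{rem}

\section{Main results}\label{s:main}

We begin with two lemmas for dimension four. They use the Godeaux--Serre construction \cite{Se}. Distinguishing homeomorphic surfaces by the divisibility of the canonical class goes back to \cite{FMM} and \cite{Sa}, and exotic structures on algebraic surfaces with finite fundamental group were studied by Hambleton and Kreck \cite{HK1}.

Let $V$ and $\omega$ be as in Proposition~\ref{prop:families}(A). Let $\widehat V=V\times\F_3$ be the Heisenberg group, with product
\[
(v,s)(w,t)=\big(v+w,\ s+t+\omega(v,w)\big).
\]
The commutator of $(v,s)$ and $(w,t)$ is $(0,2\omega(v,w))$. Set
\[
\widehat G=\widehat V\rtimes\Sp(V),\qquad Z=\{0\}\times\F_3,\qquad G=\widehat G/Z=V\rtimes\Sp(V).
\]
Fix a nontrivial character $\zeta$ of the central subgroup $Z$, and let $W$ be the sum of five copies of $\mathrm{Ind}_Z^{\widehat G}\zeta$. Its dimension $D=5|G|$ is divisible by $18$.

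The group $G$ acts on the projective space $\PP(W)$ of lines in $W$. The group $\widehat G$ acts on each line bundle $\OO(j)$, with $Z$ acting by $\zeta^{-j}$. Hence $G$ acts on $\OO(j)$ when $3\mid j$.

\begin{lema}\label{lem:X}
There is a smooth complete intersection surface $X\subset\PP(W)$, on which $G$ acts freely, with the following properties.
\begin{enumerate}
\item[(i)] $K_X\cong\OO_X(m)$ with $m>0$ and $m\equiv3\pmod{18}$, and $\OO_X(m)$ has a nonzero $G$-invariant section. The signature of $X$ is negative.

\item[(ii)] For each subgroup $A\subset V$, the fundamental class of $X/A$ has image zero in $H_4(A;\Z)$.

\item[(iii)] $X$ contains a compact simply connected four-manifold with boundary $\Phi$, disjoint from its translates by the nontrivial elements of $G$, whose intersection form contains a hyperbolic plane.
\end{enumerate}
\end{lema}

\begin{proof}
An element of $\widehat G\smallsetminus Z$ has trace zero on $\mathrm{Ind}_Z^{\widehat G}\zeta$, so it is not a scalar there. Its eigenspaces in $W$ therefore have codimension at least five. The same bound holds for the locus $\Delta\subset\PP(W)$ where the action of $G$ is not free.

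For $3\mid d$, let $R_d$ be the space of $G$-invariant forms of degree $d$. Choose a positive multiple $d_1$ of $18$ such that $R_{d_1}$ embeds the quotient variety $\PP(W)/G$ in a projective space. General linear sections of this quotient of dimensions four and three miss $\Delta/G$, and they are smooth by Bertini's theorem. Their preimages are smooth complete intersections $Y_4\supset Y_3$ with free $G$-actions, cut out by $D-5$ and $D-4$ elements of $R_{d_1}$.

We claim that if $3\mid d$, $d\ge14|G|$ and $x\notin\Delta$, then
\begin{equation}\label{eq:jets}
\text{every $13$-jet of a section of $\OO(d)$ at $x$ is attained by $R_d$.}
\end{equation}
Indeed, in this degree one can prescribe $13$-jets independently at $|G|$ distinct points. Take a form with the given jet at $x$ and with zero jet at the other points of the orbit of $x$, and add up its translates.

Fix $d\ge14|G|$ with $d\equiv3\pmod{18}$. By \eqref{eq:jets}, $R_d$ has no base points on $Y_3$, so some $f_1\in R_d$ cuts $Y_3$ transversally. Take $x\in Y_3$ with $f_1(x)\ne0$, and local coordinates $z_1,z_2,z_3$ on $Y_3$ centered at $x$. By \eqref{eq:jets} there is $f_0\in R_d$ such that $f_0/f_1$ has the same $13$-jet on $Y_3$ at $x$ as
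\[
z_1^2+z_2^3+z_3^7 .
\]
This singularity has Milnor number $12$ and hence is $13$-determined. After a change of coordinates, $f_0/f_1$ is therefore equal to this polynomial near $x$.

Transversality is a Zariski open condition on the pencil spanned by $f_0$ and $f_1$, and $f_1$ satisfies it. Thus
\[
X=Y_3\cap\{f_0=\varepsilon f_1\}
\]
is a smooth $G$-invariant complete intersection for all small $\varepsilon\ne0$. It meets a small ball about $x$, chosen disjoint from its translates, in the Milnor fiber $\Phi$ of the singularity. This fiber is simply connected, and its intersection form is the sum of $-E_8$ and two hyperbolic planes (see \cite{GS}). This proves (iii).

By adjunction, $K_X\cong\OO_X(m)$ with $m=(D-4)d_1+d-D$. Thus $m\ge d$ and $m\equiv3\pmod{18}$, and \eqref{eq:jets} gives a nonzero invariant section. If $h$ is the hyperplane class, then $p_1(X)=\big(D-(D-4)d_1^2-d^2\big)h^2$, which is negative. This proves (i).

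The classifying map $X/A\to BA$ factors through $Y_4/A$. In this manifold, $X/A$ is Poincar\'e dual to the product of the first Chern classes of the line bundles induced by $\OO(d_1)$ and $\OO(d)$. The first of these is a cube, since $G$ acts on $\OO(d_1/3)$. So the image of $[X/A]$ in $H_4(A;\Z)$ is divisible by $3$. By the K\"unneth formula this group is annihilated by $3$, and (ii) follows.
\end{proof}

By the Lefschetz hyperplane theorem, $X$ is simply connected and $h$ is a primitive element of the free abelian group $H^2(X;\Z)$. Since $m$ is odd, $X$ is not spin.

\begin{lema}\label{lem:div}
Let $A$ be a subgroup of $V$. Then $c_1(K_{X/A})$ is divisible by $3$ in $H^2(X/A;\Z)$ if and only if $\omega$ vanishes on $A$.
\end{lema}

\begin{proof}
Two holomorphic lifts of a group action on $X$ to the same line bundle differ by a character of the group, because holomorphic functions on $X$ are constant. Every character of $G$ is trivial on $V$, because $-\mathrm{Id}\in\Sp(V)$ and $|V|$ is odd. Hence the isomorphism $K_X\cong\OO_X(m)$ is $V$-equivariant.

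If $\omega$ vanishes on $A$, then $A\times\{0\}$ is a subgroup of $\widehat V$. Its action makes $\OO_X(1)$ descend to a line bundle $L$ on $X/A$ with $L^{\otimes m}\cong K_{X/A}$, and $3\mid m$.

Conversely, suppose that $c_1(K_{X/A})=3u$. Then $u$ has type $(1,1)$, so it is the first Chern class of a holomorphic line bundle. The pullback of this bundle to $X$ has first Chern class $(m/3)h$. Since $H^1(X,\OO_X)=0$, it is isomorphic to $\OO_X(m/3)$.

The preimage $\widehat A\subset\widehat V$ of $A$ now acts on $\OO_X(m/3)$ in two ways. In the action that comes from $X/A$, the subgroup $Z$ acts trivially. In the natural action it acts by $\zeta^{-m/3}$, which is nontrivial because $m/3\equiv1\pmod 6$. So $\widehat A$ has a character that is injective on $Z$. All commutators in $\widehat A$ lie in $Z$, so they are trivial, and $\omega$ vanishes on $A$.
\end{proof}

In higher dimensions we shall realize $\omega$ as a cup product on a surface.

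\begin{lema}\label{lem:surface}
Let $F$ be a group of odd order and $V$ a finite $\F_2[F]$-module with an invariant alternating form $\omega$. There is an orientable surface $\Sigma$ of genus at least two, with a free action of $F$, such that $V$ embeds as a submodule of $H^1(\Sigma;\F_2)$ and the cup product restricts to $\omega$.
\end{lema}

\begin{proof}
By Maschke's theorem, $V$ is a direct summand of $P=\F_2[F]^j$ for some $j\ge2$. Choose a bilinear form $\beta$ on $V$ with $\beta(v,w)+\beta(w,v)=\omega(v,w)$. Since $|F|$ is odd, we may replace $\beta$ by the sum of its translates and so make it invariant. Extend it by zero on an invariant complement of $V$. Then $\beta(v,w)=v\cdot b(w)$ for an equivariant map $b:P\to P$, where the dot is the standard product on $P$. The map $v\mapsto(v,b(v))$ embeds $(V,\omega)$ in $P\oplus P$, equipped with the form
\[
\big((x,y),(x',y')\big)\longmapsto x\cdot y'+x'\cdot y .
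\]

Take any orientable surface with a free action of $F$, and form the equivariant connected sum with tori at the points of $j$ orbits. The first homology of these tori is a copy of $P\oplus P$ with the above intersection form. Poincar\'e duality completes the proof.
\end{proof}

We can now prove the main theorem.

\begin{teo}\label{thm:main}
For every $n\ge4$ and $N\ge1$ there are strongly isospectral closed orientable Riemannian $n$-manifolds $M_0,\dots,M_N$ that are pairwise homeomorphic and pairwise nondiffeomorphic. They can be chosen as follows.
\begin{enumerate}
\item[(i)] If $n=4$, they are complex projective surfaces with ample canonical bundle and fundamental group $\Z_3^{2N}$, and the metrics are their K\"ahler--Einstein metrics with $\mathrm{Ric}=-g$.

\item[(ii)] If $n\ge5$, they are homeomorphic to the product of two surfaces and $T^{n-4}$.
\end{enumerate}
\end{teo}

\begin{proof}
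(i) Let $X$ be as in Lemma~\ref{lem:X}, let $C_r$ be as in Proposition~\ref{prop:families}(A), and set $M_r=X/C_r$. The surface $X/G$ has ample canonical bundle, so it has a K\"ahler--Einstein metric with $\mathrm{Ric}=-g$ by \cite{Au}, \cite{Ya}. This metric lifts to the K\"ahler--Einstein metrics of the $M_r$, which are strongly isospectral by Theorem~\ref{thm:sunada}.

We next show that the $M_r$ are homeomorphic. They have fundamental group $C_r\cong\Z_3^{2N}$ and the common universal cover $X$, which is not spin. The covering degrees are equal, so the signatures and the Euler characteristics are equal too. By Lemma~\ref{lem:X}(ii) and (F1), the $M_r$ become homeomorphic after adding the same number of copies of $S^2\times S^2$.

By Lemma~\ref{lem:X}(iii), $\Phi$ embeds in $M_r$ and its preimage in $X$ is a disjoint union of copies of $\Phi$. Hence $\lambda$ restricts on $\pi_2(\Phi)=H_2(\Phi;\Z)$ to the ordinary intersection form of $\Phi$. By (F3), $M_r$ has $S^2\times S^2$ as a topological connected summand. By (F2), the $M_r$ are pairwise homeomorphic.

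To distinguish them smoothly, let $\delta(M_r)$ be the least degree of a connected covering of $M_r$ on which the pullback of $c_1(K_{M_r})$ is divisible by $3$. Each $M_r$ is minimal and of general type. It has $p_g>0$ and negative signature, by Lemma~\ref{lem:X}(i) and the $V$-equivariance of $K_X\cong\OO_X(m)$. A diffeomorphism $M_r\to M_s$ therefore preserves orientation, and (F4) gives $\delta(M_r)=\delta(M_s)$.

The connected coverings of $M_r$ are the surfaces $X/A$ with $A\subset C_r$. Since $\omega$ has rank $2r$ on $C_r$, the largest subspaces on which it vanishes have codimension $r$. Lemma~\ref{lem:div} gives
\[
\delta(M_r)=3^r ,
\]
so the $M_r$ are pairwise nondiffeomorphic.

\smallskip

(ii) In this part, homology and cohomology have coefficients in $\F_2$. Take $F,V,\omega,C_r$ from Proposition~\ref{prop:families}(C), and take $\Sigma$ with $V\subset H^1(\Sigma)$ from Lemma~\ref{lem:surface}. Composing Poincar\'e duality with an equivariant projection onto $V$, we obtain an equivariant map
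\[
k:H_1(\Sigma)\longrightarrow H^1(\Sigma)\qquad\text{with image }V.
\]
We shall use $k$ both to define coverings and to define a smooth structure.

Let $\widetilde\Sigma\to\Sigma$ be the regular covering with group $V$ given by $\pi_1(\Sigma)\to H_1(\Sigma)\to V$. Since $k$ is equivariant, $\widetilde\Sigma\to\Sigma/F$ is also regular. Its group $G$ is an extension of $F$ by $V$ inducing the given action on $V$. Let $G$ act on
\[
X=\widetilde\Sigma\times\Sigma\times T^{n-4}
\]
by deck transformations on the first factor, through $F$ on the second, and trivially on the third. The action is free, and
\[
B:=X/G=\big((\Sigma\times\Sigma)/F\big)\times T^{n-4},\qquad
X/C_r=\Sigma_r\times\Sigma\times T^{n-4},
\]
where $\Sigma_r=\widetilde\Sigma/C_r$. The coverings $\Sigma_r\to\Sigma$ have the same degree, which is larger than one. So we may identify all the $\Sigma_r$ with one surface $\Sigma'$, whose genus exceeds that of $\Sigma$.

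Now regard $k$ as an $F$-invariant element of $H^1(\Sigma)\otimes H^1(\Sigma)\subset H^2(\Sigma\times\Sigma)$. Because $|F|$ is odd, $k$ is the pullback of its transfer $\bar k\in H^2((\Sigma\times\Sigma)/F)$. Let $t$ generate $H^1$ of the first circle of $T^{n-4}$. The class $\bar k\,t\in H^3(B)$ is pulled back from a five-manifold, so by (S2) it equals $\kappa(\sigma)$ for some $\sigma\in[B,\TO]$.

Choose a metric on $B_\sigma$, and let $M_r$ be $X/C_r$ with the lifted smooth structure $\sigma_r$ and the lifted metric. The $M_r$ are strongly isospectral by Theorem~\ref{thm:sunada}, and they are all homeomorphic to $\Sigma'\times\Sigma\times T^{n-4}$.

By naturality, $\kappa(\sigma_r)=k_r\,t$, where $k_r\in H^1(\Sigma')\otimes H^1(\Sigma)$ corresponds to the composite
\[
H_1(\Sigma_r)\longrightarrow H_1(\Sigma)\stackrel{k}{\longrightarrow}H^1(\Sigma).
\]
By the definition of $\Sigma_r$, the image of this composite is $C_r$.

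Suppose that $M_r$ and $M_s$ are diffeomorphic. Lemma~\ref{lem:standard} gives $f$ as in \eqref{eq:standard} with
\[
k_r\,t=f^*(k_s\,t)=(f_1\times f_2)^*k_s\cdot(A^*t+w^*t).
\]
Taking K\"unneth components in $H^1(\Sigma')\otimes H^1(\Sigma)\otimes H^1(T^{n-4})$, we get
\[
k_r\otimes t=(f_1\times f_2)^*k_s\otimes A^*t .
\]
Both sides are nonzero, so $k_r=(f_1\times f_2)^*k_s$. Comparing images gives $C_r=f_2^*C_s$. Since $f_2^*$ preserves the cup product, $\omega$ has the same rank on $C_r$ and on $C_s$. Hence $r=s$.
\end{proof}

\section{Some special families}\label{s:examples}

We first show that the spectra cannot tell the standard torus from an exotic one. The metrics in the next theorem are not asserted to be flat.

\begin{teo}\label{thm:tori}
If $n\ge7N+1$, there are $N+1$ strongly isospectral, pairwise nondiffeomorphic Riemannian manifolds homeomorphic to $T^n$, one of which is diffeomorphic to $T^n$. In particular, for every $n\ge8$ the standard $n$-torus and an exotic $n$-torus carry strongly isospectral metrics.
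\end{teo}

\begin{proof}
We use Proposition~\ref{prop:families}(B), and cohomology with coefficients in $\F_2$. Let $\Lambda=\{x\in\Z^6:\sum x_i=0\}$, with $F_1$ permuting the coordinates. Reduction modulo $2$ identifies $\Lambda/2\Lambda$ with $V_1$. For a subspace $A\subset V_1$, let $\Lambda_A\subset\Lambda$ be its preimage and put $T_A=(\Lambda\otimes\R)/\Lambda_A$, a five-dimensional torus.

Let $F_1\cong\Z_2^2$ act freely on $T^2$ by translations. Then $G_1=V_1\rtimes F_1$ acts freely on $T_{\{0\}}\times T^2$. The quotient by $A$ is $T_A\times T^2$, and the quotient by $G_1$ is $B_1=(T_{V_1}\times T^2)/F_1$.

For $j=1,2,3$, let $S_j$ be the two-torus with coordinates numbered $2j-1$ and $2j$, and let $x_{2j-1},x_{2j}$ be the corresponding basis of $H^1(S_j)$. The coordinate map $T_{V_1}\to S_j$ is $F_1$-equivariant, so $B_1$ maps to the four-manifold $Q_j=(S_j\times T^2)/F_1$. The sum of the two pullbacks of the M\"obius line bundle is an $F_1$-equivariant plane bundle on $S_j$ with $w_2=x_{2j-1}x_{2j}$. It induces a plane bundle $\xi_j$ on $Q_j$.

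Let $t$ generate $H^1(S^1)$. By (S2) there is $\theta_j\in[Q_j\times S^1,\TO]$ with $\kappa(\theta_j)=w_2(\xi_j)\,t$. Let $\theta\in[B_1\times S^1,\TO]$ be the sum of the pullbacks of $\theta_1,\theta_2,\theta_3$.

By (S2) again, the pullback of $\theta_j$ to $S_j\times T^2\times S^1$ comes from $S_j\times S^1$. Hence the pullback of $\theta$ to $T_A\times T^2\times S^1$ comes from an element $\theta_A\in[T_A\times S^1,\TO]$ with
\[
\kappa(\theta_A)=(x_1x_2+x_3x_4+x_5x_6)\,t .
\]
We identify the cohomology of a torus with the alternating forms on its lattice modulo $2$. The class in parentheses is then the pullback of $\omega_1|_A$ under the surjection $\Lambda_A\to A$. For $A=C$ it vanishes. Since $T_C\times S^1$ has dimension six, (S2) gives $\theta_C=0$. For $A=C'$ the class has rank two.

Now let $G=G_1^N$ act on $X=(T_{\{0\}}\times T^2)^N\times T^{n-7N}$, with quotient $B=B_1^N\times T^{n-7N}$. Using always the first circle of the last factor, we have $N$ projections $B\to B_1\times S^1$. Let $\sigma$ be the sum of the $N$ pullbacks of $\theta$. Choose a metric on $B_\sigma$, and lift it and the smooth structure to the tori $X/C_r$, with $C_r$ as in \eqref{eq:Cr}. The resulting manifolds are strongly isospectral by Theorem~\ref{thm:sunada}.

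Let $\sigma_r$ be the lifted structure. We have $\sigma_0=0$, so the first torus is standard. For $r\ge1$, the class $\kappa(\sigma_r)$ is the product of $t$ with a two-form of rank $2r$ in the variables of the first $N$ factors. The radical of this three-form has codimension $2r+1$. This number is invariant under $\mathrm{GL}_n(\Z)$, so by Lemma~\ref{lem:standard} the manifolds are pairwise nondiffeomorphic.
\end{proof}

Theorem~\ref{thm:sunada} cannot produce nonisometric simply connected manifolds. For these we use Sutton's version of it for connected groups \cite{Sut}, with a pair of subgroups found by An, Yu and Yu \cite{AYY}. Let $G=\SU(6)$ and
\[
H_1=\{\mathrm{diag}(A,\bar A):A\in\mathrm U(3)\},\qquad H_2=\SU(2)\times\SO(4).
\]
Both subgroups have dimension nine. The next lemma is due to those authors; we include its short proof.

\begin{lema}\label{lem:AYY}
If $P$ is a smooth principal $G$-bundle over a closed manifold, then $P/H_1$ and $P/H_2$ carry isospectral metrics.
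\end{lema}

\begin{proof}
Elements of $H_1$ and of $H_2$ have eigenvalues $z_1^{\pm1},z_2^{\pm1},z_3^{\pm1}$. On such elements a character of $G$ is a linear combination of products $f(z_1)f(z_2)f(z_3)$, where $f=\sum a_jz^j$ is a Laurent polynomial with $a_j=a_{-j}$. By Weyl's integration formula, the averages of such a product over $H_1$ and $H_2$ are the two sides of the identity
\[
\det(a_{i-j})_{1\le i,j\le3}=(a_0-a_2)(a_0^2+a_0a_2-2a_1^2).
\]
Thus $\dim E^{H_1}=\dim E^{H_2}$ for every finite-dimensional $G$-module $E$.

Give $P$ a connection metric with a bi-invariant metric on the fibers. Then $P\to P/H_j$ is a Riemannian submersion with totally geodesic fibers. So the eigenspaces of $P/H_j$ are the spaces $E^{H_j}$, where $E$ runs over the eigenspaces of $P$.
\end{proof}

The manifolds $P/H_1$ and $P/H_2$ need not be homeomorphic. We correct this by an exchange in the spirit of the flip of \cite{LMR}: we take two smooth structures on the base, and assign them to $H_1$ and $H_2$ in the two possible orders.

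\begin{teo}\label{thm:sc}
There are $N+1$ isospectral simply connected closed Riemannian manifolds of dimension $86N$ that are pairwise homeomorphic and pairwise nondiffeomorphic.
\end{teo}

\begin{proof}
In this proof cohomology has coefficients in $\F_7$. For a real vector bundle $\xi$, put $s(\xi)=p_1(\xi)^2-2p_2(\xi)$. This class is additive, and it is the sum of the fourth powers of the Pontryagin roots of $\xi$.

Let $B$ be the boundary of a smooth regular neighborhood in $\R^{18}$ of an eight-dimensional simplicial model of $K=S^7\cup_7e^8$. It is a stably parallelizable $17$-manifold, and by general position the natural map $B\to K$ is $9$-connected. Thus $B$ is $6$-connected and $H^8(B)\cong\F_7$.

Let $P\to B$ be the pullback, under $B\to K\to S^8$, of the $G$-bundle given by a generator of $\pi_7(G)$. On $S^8$ this bundle has $c_4=\pm6$. Hence $y=c_4(P)$ generates $H^8(B)$, while $c_2(P)=c_3(P)=0$.

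A generator of $\widetilde{KO}(S^8)$ has $p_2=\pm6$. By (S1) and (S4), the class $s(TB_\sigma)$ therefore takes every value in $H^8(B)$ as $\sigma$ varies. So for $c=0,1$ there is a smooth structure $B(c)$ on $B$ with
\[
s\big(TB(c)\oplus\mathrm{Ad}\,P\big)=c\,y .
\]
Make $P$ a smooth bundle over $B(c)$, and let $E_j(c)=P/H_j$. This is a simply connected $43$-manifold, whose underlying topological manifold $E_j$ does not depend on $c$. By Lemma~\ref{lem:AYY} we may give $E_1(c)$ and $E_2(c)$ isospectral metrics. It follows that
\[
Y=E_1(0)\times E_2(1)\qquad\text{and}\qquad Y'=E_1(1)\times E_2(0)
\]
are both homeomorphic and isospectral. The same is then true of the manifolds $M_r=(Y')^r\times Y^{N-r}$, for $0\le r\le N$.

To distinguish them we compute $s$. The bundle $TE_j(c)\oplus(P\times_{H_j}\mathfrak h_j)$ is the pullback of $TB(c)\oplus\mathrm{Ad}\,P$, so
\begin{equation}\label{eq:s}
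s(TE_j(c))=c\,y-s(P\times_{H_j}\mathfrak h_j).
\end{equation}

On $E_1$, let $u_1,u_2,u_3$ be the Chern classes of the $\mathrm U(3)$-bundle $P\to E_1$. Computing the pullbacks of $c_2(P)$ and $c_4(P)$ gives $2u_2-u_1^2=0$ and $u_2^2-2u_1u_3=y$. Hence the right side of \eqref{eq:s} is a multiple of $u_1$, and
\begin{equation}\label{eq:sE1}
s(TE_1(c))\in H^2(E_1)\cdot H^6(E_1).
\end{equation}

For $E_2$, write the weights of $H_2$ on $\mathbb C^6$ as $\pm\alpha$, from $\SU(2)$, and $\pm\beta,\pm\gamma$, from $\SO(4)$. Then $H^*(BH_2)=\F_7[q,v,e]$, with $q=\alpha^2$, $v=\beta^2+\gamma^2$ and $e=\beta\gamma$. Up to homotopy, $E_2\to BH_2\times B$ is the fibration with fiber $G$ pulled back from the diagonal of $BG$. The exterior generators of $H^*(G)$ transgress to the differences of the Chern classes from the two factors. Those of degrees $3$, $5$ and $7$ thus transgress to
\[
-(q+v),\qquad 0,\qquad qv+e^2-y .
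\]
The Serre spectral sequence now shows that $H^i(E_2)=0$ for $i=1,2,3$, and that $q,e$ is a basis of $H^4(E_2)$. It also shows that the kernel of $H^8(BH_2\times B)\to H^8(E_2)$ is spanned by the multiples of $q+v$ and by $qv+e^2-y$. Consequently $v=-q$ and $y=e^2-q^2$ on $E_2$, and the product map $\Sym^2H^4(E_2)\to H^8(E_2)$ is injective.

The positive roots of $H_2$ are $2\alpha$ and $\beta\pm\gamma$. Their fourth powers add up to $16q^2+2v^2+8e^2=4q^2+e^2$. By \eqref{eq:s},
\begin{equation}\label{eq:sE2}
s(TE_2(1))=2q^2,\qquad s(TE_2(0))=-4q^2-e^2 .
\end{equation}

Let $\nu(M)$ be the least dimension of a subspace $U\subset H^4(M)$ such that
\[
s(TM)\in U\cdot U+H^2(M)\cdot H^6(M),
\]
where a product of subspaces means the span of the products of their elements. This is a diffeomorphism invariant. By \eqref{eq:sE1} and \eqref{eq:sE2}, $\nu(M_r)\le(N-r)+2r$.

For the opposite inequality, restrict to the submanifold $E_2^N\subset M_r$ obtained by fixing a point in each factor $E_1$. By the K\"unneth formula, $H^2(E_2^N)=0$ and $\Sym^2H^4(E_2^N)\to H^8(E_2^N)$ is injective. By \eqref{eq:sE2}, the restriction of $s(TM_r)$ is the image of a symmetric tensor of rank $N+r$. Such a tensor cannot lie in the symmetric square of a subspace of smaller dimension. Hence $\nu(M_r)=N+r$, and the $M_r$ are pairwise nondiffeomorphic.
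\end{proof}

\begin{rem}\label{rem:open}
\textbf{Open questions.}

(i) Can an exotic sphere and the standard sphere carry isospectral metrics? Our constructions need either a nontrivial fundamental group or nontrivial intermediate cohomology.

(ii) Are there simply connected examples in dimension four? Are there simply connected examples, in any dimension, that are isospectral on forms of all degrees? Theorem~\ref{thm:sc} concerns functions only.

(iii) Does the last assertion of Theorem~\ref{thm:tori} hold for $n=5,6,7$?
\end{rem}

\end{document}
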